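# An Incremental Approach to Subdiffusive Fluctuations in First-Passage Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat first-passage percolation on $\mathbb Z^d$ as a noisy dynamical system and compare copies of it driven by independent noises. The edge times are i.i.d., with an exponential moment and a subcritical mass at zero. On the square lattice, we prove that the passage time over distance $n$ has variance $O(n^{1-2\varepsilon})$ for an absolute constant $\varepsilon>0$. The fluctuation exponent is therefore strictly below $1/2$. For $d\ge3$ we obtain $O(n^{1-2\varepsilon/\log\log n})$. Both estimates improve on the bound $O(n/\log n)$ of Benjamini, Kalai and Schramm. The same savings hold for the rate of convergence to the time constant.

## 1 Introduction

Give each edge of $\mathbb Z^d$ an independent random time, and let $T(0,x)$ be the least total time of a path from $0$ to $x$. Along a *fixed* path of $n$ edges, the total time fluctuates on the scale $n^{1/2}$. The time of the *best* path is believed to fluctuate on a polynomially smaller scale $n^\chi$, with $\chi=1/3$ in the plane. Proving that $\chi<1/2$ is one of the central open problems of first-passage percolation (see [3, Chapter 3]).

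Kesten [16] showed that $\operatorname{Var}T(0,x)=O(n)$ when $|x|=n$. Benjamini, Kalai and Schramm [6] improved this to $O(n/\log n)$ for two-valued times, and their bound was extended to general laws in [5, 10, 11]. These proofs rest on hypercontractivity or logarithmic Sobolev inequalities, which save only one logarithm. For the gap between $\mathbb ET(0,x)$ and its linear approximation, Alexander [1] proved $O(n^{1/2}\log n)$ and Tessera [19] proved $O((n\log n)^{1/2})$.

Basu, Sidoravicius and Sly [4] have obtained a power saving in the variance for planar models that are *rotationally invariant*, so that the limit shape is a disc. On the lattice, the curvature of the limit shape is not understood. To our knowledge, $n/\log n$ has remained the best bound there, even for exponential times on $\mathbb Z^2$.

This paper proves that, for large $n=|x|$,

$$\operatorname{Var}T(0,x)\le n^{1-2\varepsilon}\quad(d=2),\qquad\operatorname{Var}T(0,x)\le n^{1-2\varepsilon/\log\log n}\quad(d\ge3).$$

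The bounds hold in every direction and require no assumption on the limit shape.

The approach resembles the stochastic contraction theory of Pham, Tabareau and Slotine [17]. They run two copies of a system with *distinct, independent* noises, and bound their mean square distance through an inequality $\widetilde AV\le-2\lambda V+2C$, where $\widetilde A$ is the generator. No nominal trajectory has to be known, which suits a model whose limit shape is unknown. However, first-passage percolation is only non-expanding in time. The contraction we find acts across *scales* instead.

In section 2 we prove such an inequality for a layered version of the model. If the variance per unit length did not drop from one scale to the next, the passage time would be nearly a sum of independent contributions. We rule this out with two copies that receive independent noises in the middle and a common noise on both sides. Their optimal paths must meet on both sides, and exchanging the middle portions contradicts additivity.

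In section 3 we apply the result to the lattice, first to the fluctuations and then to the mean.

Several ingredients have precedents. Gaining a constant factor at each of many scales is also the strategy of [4]. Small translations of the endpoints are used in [6, 12]. Exchanging portions of crossing paths is classical (see e.g. [2]), and the link between variance and overlap of optimal paths is a theme of [9].

## 2 Main results

### 2.1 Background

#### 2.1.1 First-passage percolation

Let $d\ge2$, and let $|\cdot|$ be the $\ell^1$ norm. The edge times $\tau_e\ge0$ are i.i.d. and satisfy

$$\mathbb P(\tau_e=0)<p_c(d),\qquad\mathbb E\exp(a\tau_e)<\infty\ \text{ for some }a>0,\tag{2.1}$$

where $p_c(d)$ is the bond percolation threshold. The time constant $\mu(x)=\lim_k\mathbb ET(0,kx)/k$ then extends to a norm on $\mathbb R^d$ with the symmetries of the lattice [15]. We need three known estimates, whose constants depend on $d$ and on the law of $\tau_e$.

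- **(F1)** [15, Proposition 5.8] The probability that some self-avoiding path from $0$ has at least $k$ edges and total time less than $c_1k$ is at most $Ce^{-ck}$.
- **(F2)** [16, 10] For $x\ne0$ and $t\ge0$, $\ \mathbb P(|T(0,x)-\mathbb ET(0,x)|\ge t|x|^{1/2})\le Ce^{-ct}$.
- **(F3)** [1] $0\le\mathbb ET(0,x)-\mu(x)\le C|x|^{1/2}\log(2+|x|)$.

#### 2.1.2 Functions of independent noises

In the rest of section 2, $C$ denotes absolute constants, $\|\cdot\|_p$ is the $L^p$ norm, and $\|\cdot\|=\|\cdot\|_2$.

Let $G$ be a function of independent variables $\xi_1,\dots,\xi_K$. Write $\mathbb E_A$ and $\operatorname{Var}_A$ for the mean and variance over the variables indexed by $A$, the others being frozen. Put

$$\Delta_i=G-\mathbb E_iG,\qquad f_i=\mathbb E(G\mid\xi_i)-\mathbb EG=\mathbb E(\Delta_i\mid\xi_i).$$

In the orthogonal Hoeffding decomposition $G=\sum_SG_S$, one has $\Delta_i=\sum_{S\ni i}G_S$ and $f_i=G_{\{i\}}$. Consequently,

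$$\operatorname{Var}G\le\tfrac12\sum_i\big(\|\Delta_i\|^2+\|f_i\|^2\big),\tag{2.2}$$

$$\Big\|G-\mathbb E_AG-\sum_{i\in A}f_i\Big\|^2\le\sum_{i\in A}\big(\|\Delta_i\|^2-\|f_i\|^2\big).\tag{2.3}$$

Revealing the variables of $A$ one at a time gives a martingale whose increments are conditional expectations of the $\Delta_i$. The martingale Rosenthal inequality [13] and Jensen's inequality then give, for $p\ge4$,

$$\|G-\mathbb E_AG\|_p\le Cp\Big[\Big(\sum_{i\in A}\|\operatorname{Var}_iG\|_{p/2}\Big)^{1/2}+\Big(\sum_{i\in A}\|\Delta_i\|_p^p\Big)^{1/p}\Big].\tag{2.4}$$

In particular, we can fix an absolute integer $M\ge4$ such that

$$\mathbb E(G-\mathbb EG)^4\le\frac M4\Big[K\sum_i\mathbb E(\operatorname{Var}_iG)^2+\sum_i\mathbb E\Delta_i^4\Big].\tag{2.5}$$

### 2.2 The variance contraction theorem

#### 2.2.1 Settings

Fix non-zero $q,v\in\mathbb Z^d$ with $q\cdot v=0$, and integers $h$ and $r>2|q|$. The *level* of a vertex $z$ is $q\cdot z$. For $i\in\mathbb Z$, *layer* $i$ is the subgraph induced by the vertices with level in $(h+(i-1)r,\,h+ir]$. Its *entries* are its vertices adjacent to layer $i-1$, and its *exits* are those adjacent to layer $i+1$.

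The noise $\omega$ assigns a weight to each edge of each layer. We assume throughout:

**(H1)** The weights are i.i.d., have no atoms, and lie in $[b_0,b]$ with $b_0>0$.

A *route* $\gamma$ across an interval $I$ of layers consists of one walk in each layer of $I$, from an entry to an exit. These walks are its *pieces*. Between consecutive layers, the route *jumps* from the end $y$ of one piece to the start $z$ of the next, at cost $b|z-y|$. Its cost $\omega(\gamma)$ is the sum of its edge weights and jump costs. Its endpoints are denoted by $\gamma^-$ and $\gamma^+$.

A *boundary problem* on $I$ is a function

$$G(\omega)=\min_\gamma\big\{\alpha(\gamma^-)+\omega(\gamma)+\beta(\gamma^+)\big\},$$

where the data $\alpha,\beta:\mathbb Z^d\to[0,\infty)$ are $b$-Lipschitz and tend to infinity at infinity. Equivalently, $G$ is the minimum of $\mathbf a+\beta$, where $\mathbf a$ is the final state of the system

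$$\mathbf a_i(z)=\min_{\pi\text{ a piece in layer }i}\big\{\mathbf a_{i-1}(\pi^-)+\omega(\pi)+b|z-\pi^+|\big\}$$

started from $\alpha$. This system is non-expanding in the supremum norm.

We shall use the following elementary facts.

1. Only finitely many routes can ever be optimal, so $G$ depends on finitely many weights.
2. Optimal pieces are self-avoiding, so distinct candidates for the optimum have distinct edge sets. By (H1), the optimal route is almost surely unique. The same holds for the cheapest portion of a route between two given vertices.
3. Freezing the noise outside a subinterval of $I$ gives a boundary problem on that subinterval.
4. For any function $f$ of the noise, let $f^s$ be $f$ evaluated on the noise translated by $sv$. Then $G^s$ is a boundary problem with translated data, and
$$|G-G^1|\le L:=2b|v|.\tag{2.6}$$

#### 2.2.2 Comparing two trajectories

Two routes *touch* in a layer if their pieces there share a vertex. They touch between two consecutive layers if their jumps $y\to z$ and $y'\to z'$ satisfy

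$$|z'-y|+|z-y'|\le|z-y|+|z'-y'|.$$

**Lemma 1.** *Let $G,G'$ be boundary problems, and let $\omega,\omega'$ agree outside a set $J$ of layers. Suppose that optimal routes for $G(\omega)$ and $G'(\omega')$ touch before all layers of $J$ and again after all of them. Then*

$$D:=G(\omega')+G'(\omega)-G(\omega)-G'(\omega')\le0.\tag{2.7}$$

**Proof.** Cut the routes at these two places into $\gamma_1\gamma_2\gamma_3$ and $\gamma_1'\gamma_2'\gamma_3'$. Use $\gamma_1\gamma_2'\gamma_3$ to bound $G(\omega')$, and $\gamma_1'\gamma_2\gamma_3'$ to bound $G'(\omega)$. Each middle portion is evaluated in its original noise, and the two noises agree on the outer portions. The total cost of the jumps does not increase. $\square$

Now group the layers into consecutive *blocks* of equal size, and consider boundary problems on intervals of blocks. We use the notation of section 2.1.2, with $\xi_i$ the noise in block $i$. Primes refer to $G'$.

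**Definition 1.** Block $i$ is *$\eta$-additive* for $G$ if

$$1-\eta\le\|f_i\|^2\le\|\Delta_i\|^2\le1+\eta\qquad\text{and}\qquad\mathbb E\Delta_i^4\le4M.$$

Such a block also satisfies $\mathbb Ef_i^4\le4M$.

By a *pair of noises* $(\omega,\omega')$ we mean that $\omega'$ is obtained from $\omega$ by resampling a prescribed set of blocks independently. Suppose that this set is $J$, and that its blocks are $\eta$-additive for both $G$ and $G'$. Then $\mathbb E_JG$ and $\mathbb E_JG'$ cancel in (2.7), and (2.3) gives

$$\|D-Z\|^2\le32\eta|J|,\qquad Z:=\sum_{i\in J}\big[(f_i-f_i')(\omega')-(f_i-f_i')(\omega)\big].\tag{2.8}$$

The variable $Z$ is symmetric, whereas $D\le0$ whenever the routes touch on both sides of $J$. The next lemma forces them to touch.

**Lemma 2.** *For each $\delta\in(0,1)$ there are an integer $N(\delta)$ and $\theta(\delta)\in(0,1)$ with the following property. Let $A$ be a set of $N(\delta)$ blocks that are $\theta(\delta)$-additive for both $G$ and $G'$, and suppose that $\|f_i-f_i'\|\le\theta(\delta)$ for $i\in A$. Let $(\omega,\omega')$ be a pair of noises that agree on $A$. Then, with probability at least $1-\delta$, the optimal routes for $G(\omega)$ and $G'(\omega')$ share an edge in $A$.*

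**Proof.** Let $\mathcal D$ be the event that they share no edge in $A$. Put $\zeta=\delta/32$, and let $t$ be the $(3\zeta/2)$-quantile of the standard normal law. Take $N(\delta)=k\ell$, where $k=\lceil16/(\zeta\delta)\rceil$ and $\ell$ is chosen below. Split $A$ into $k$ groups of $\ell$ blocks.

For a group $B$, set

$$S=\frac1{\sqrt\ell}\sum_{i\in B}f_i(\omega),\qquad Y=\frac{(G-\mathbb E_BG)(\omega)}{\sqrt\ell},\qquad Y'=\frac{(G'-\mathbb E_BG')(\omega')}{\sqrt\ell}.$$

By (2.3), both $\|Y-S\|$ and $\|Y'-S\|$ are at most $\sqrt{2\theta}+\theta$. By the Berry–Esseen theorem, the distribution function of $S$ is uniformly close to the normal one when $\ell$ is large and $\theta$ is small. We can therefore fix $\ell$ and $\theta$, depending only on $\delta$, so that the events

$$\mathcal E_B=\{S\le t\},\qquad\mathcal U=\{Y\le t\},\qquad\mathcal U'=\{Y'\le t\}$$

satisfy

$$\zeta\le\mathbb P(\mathcal E_B)\le2\zeta,\qquad\mathbb P(\mathcal U\triangle\mathcal E_B)\le\zeta^2,\qquad\mathbb P(\mathcal U'\triangle\mathcal E_B)\le\zeta^2.$$

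Let $\mathcal F$ be generated by both noises outside $B$. Given $\mathcal F$, the event $\mathcal U$ says that some route has total value at most a fixed threshold. For each route, this is a decreasing condition on the weights of its edges in $B$. The same is true of $\mathcal U'$. On $\mathcal D\cap\mathcal U\cap\mathcal U'$, the two conditions are met on disjoint sets of edges. The van den Berg–Kesten inequality (lemma 6 in the Appendix) gives

$$\mathbb P(\mathcal D\cap\mathcal U\cap\mathcal U'\mid\mathcal F)\le\mathbb P(\mathcal U\mid\mathcal F)\,\mathbb P(\mathcal U'\mid\mathcal F).$$

Since $\mathcal E_B$ is independent of $\mathcal F$, each factor is within $\zeta^2$ of $\mathbb P(\mathcal E_B)$ in $L^1$. Hence

$$\mathbb P(\mathcal D\cap\mathcal E_B)\le\mathbb P(\mathcal E_B)^2+4\zeta^2\le8\zeta^2.$$

Let $Q$ be the fraction of groups for which $\mathcal E_B$ occurs. These events are independent, so Chebyshev's inequality yields

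$$\mathbb P(\mathcal D)\le\mathbb P(Q<\zeta/2)+\frac2\zeta\,\mathbb E(Q\mathbf 1_{\mathcal D})\le\frac8{k\zeta}+16\zeta\le\delta.\qquad\square$$

We measure the effect of a translation on block $i$ by $\varphi_i(s)=\|f_i-f_i^s\|$.

**Lemma 3.** *There are absolute constants $\kappa\in(0,1/3)$, $\eta_1>0$ and $N_1$ such that, for any boundary problem and any integer $s$, fewer than $N_1$ blocks are $\eta_1$-additive with $\kappa/2\le\varphi_i(s)\le3\kappa$.*

**Proof.** Put $N=N(1/10)$, $\kappa=\theta(1/10)/3$ and $\eta_1=\kappa^2/32000$. Let $N_1=2N+\ell$, with $\ell$ chosen below.

Suppose there are $N_1$ such blocks. Let $J$ consist of the middle $\ell$ of them, resample $J$, and take $G'=G^s$. Lemma 2 applies to the first $N$ of the blocks and to the last $N$. By lemma 1,

$$\mathbb P(D>0)\le1/5.$$

The terms of $Z$ in (2.8) are independent and centred. Their variances are at least $\kappa^2/2$, and their fourth moments are bounded by an absolute constant. For a large absolute $\ell$, the Berry–Esseen theorem gives $\mathbb P(Z>\kappa\sqrt\ell/10)\ge2/5$. By (2.8),

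$$\mathbb P\big(|D-Z|>\kappa\sqrt\ell/10\big)\le3200\,\eta_1/\kappa^2=1/10.$$

Thus $\mathbb P(D>0)\ge3/10$, a contradiction. $\square$

#### 2.2.3 The basic variance contraction theorem

Let $F$ be a boundary problem on layers $1,\dots,m$. Its data may depend on an additional independent noise, to which we give the index $0$. For $p\ge4$ and $F\in L^p$, define the *noise intensity*

$$\sigma_p=\max_{0\le i\le m}\|F-\mathbb E_iF\|_p,$$

where the indices $i\ge1$ now refer to single layers. Our second hypothesis involves a number $R\ge16$.

**(H2)** $F$ does not depend on the weights outside the ball of radius $R$ about the origin.

For an interval $I\subset\{1,\dots,m\}$, our Lyapunov-like function is

$$V_I=\max\Big\{(\operatorname{Var}_IF)^2,\ \frac1M\,\mathbb E_I(F-\mathbb E_IF)^4\Big\}.$$

It is a function of the noise outside $I$. Note that $2\operatorname{Var}_IF$ is the mean square distance between the outputs of two copies driven by independent noises in $I$.

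**Lemma 4.** *Assume* (H1) *and* (H2), *and put $K=M+\lceil2N_1\log_2(4R)\rceil$. There is an absolute $\lambda\in(0,1/4]$ such that, whenever $I$ is divided into consecutive blocks $I_1,\dots,I_K$ of equal size,*

$$\frac{V_I}{K^2}\le e^{-2\lambda}\,\frac1K\sum_{i=1}^K\mathbb E_IV_{I_i}+CL^4.\tag{2.9}$$

**Proof.** Freeze the noise outside $I$, so that $F$ becomes a boundary problem $G$ on $K$ blocks. Define $u_i,u\ge0$ by

$$u_i^2=\mathbb E_IV_{I_i},\qquad u^2=\frac1K\sum_iu_i^2.$$

Then $\mathbb E(\operatorname{Var}_iG)^2\le u_i^2$, $\ \|\Delta_i\|^2\le u_i$, and $\mathbb E\Delta_i^4\le Mu_i^2$. Since $K\ge M$, inequalities (2.5) and (2.2) give

$$\frac1M\,\mathbb E(G-\mathbb EG)^4\le\tfrac12K^2u^2,\qquad\operatorname{Var}G\le Ku.\tag{2.10}$$

Let $\eta=\eta_1$, so that $\eta<\kappa$. If $L>\eta\sqrt u$, then (2.10) gives $V_I\le K^2L^4/\eta^4$, and we are done. Otherwise, rescale the weights, the data and $b$ so that $u=1$ and $L\le\eta$.

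Every block satisfies

$$\tfrac12\big(\|\Delta_i\|^2+\|f_i\|^2\big)\le u_i\le\tfrac12(1+u_i^2).$$

Consider a block that is not $\eta$-additive. If $|u_i-1|>\eta/2$, the second inequality has slack at least $\eta^2/8$. If $|u_i-1|\le\eta/2$, additivity can fail only through $\|f_i\|^2<1-\eta$, and the first inequality has slack at least $\eta/4$. Summing in (2.2), we obtain

$$\operatorname{Var}G\le K-\frac{\eta^2}8\,\#\{i:\text{block }i\text{ is not }\eta\text{-additive}\}.\tag{2.11}$$

It remains to count the $\eta$-additive blocks. For such a block:

- $\varphi_i(1)\le L<\kappa$, by (2.6);
- $\varphi_i(2s)\le2\varphi_i(s)$, by stationarity;
- for $s>2R$, the variables $f_i$ and $f_i^s$ are independent, so $\varphi_i(s)=\sqrt2\,\|f_i\|>\kappa$.

Hence there is a power of two $s\in[2,4R]$ with

$$\kappa\le\varphi_i(s)<2\kappa.\tag{2.12}$$

By lemma 3, each value of $s$ serves fewer than $N_1$ blocks. So at most $K/2$ blocks are $\eta$-additive, and (2.11) gives $\operatorname{Var}G\le e^{-\lambda}K$ with $\lambda=\eta^2/16$. Since $1/2\le e^{-2\lambda}$, this and (2.10) prove (2.9). $\square$

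**Theorem 1 (Variance contraction).** *Assume* (H1) *and* (H2). *There is an absolute $\varepsilon_0>0$ such that, for all $p\ge4$,*

$$\|F-\mathbb EF\|_p\le Cp^2(\sigma_p+L)\,m^{1/2-\varepsilon_0/\log\log R}.$$

**Proof.** Let $g_k=K^{-2k}\max\|V_I\|_{p/4}$, the maximum being over intervals of $K^k$ layers. Jensen's inequality gives $g_0\le\sigma_p^4$, and lemma 4 gives

$$g_{k+1}\le e^{-2\lambda}g_k+CL^4K^{-2k}.$$

Since $e^{2\lambda}K^{-2}\le1/2$, iteration yields

$$g_k\le C(\sigma_p+L)^4e^{-2\lambda k}.\tag{2.13}$$

Take the largest $k$ with $K^k\le\sqrt m$. Partition $\{0,\dots,m\}$ into $\{0\}$, full intervals of $K^k$ layers, and at most one shorter interval. There are at most $3m/K^k$ parts. By (2.4), each part $I$ satisfies

$$\|\operatorname{Var}_IF\|_{p/2}^{1/2}\le\|F-\mathbb E_IF\|_p\le CpK^{k/2}\sigma_p.$$

For the full intervals, (2.13) also gives

$$\|\operatorname{Var}_IF\|_{p/2}\le CK^ke^{-\lambda k}(\sigma_p+L)^2.$$

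Applying (2.4) with the parts as variables, we get

$$\|F-\mathbb EF\|_p\le Cp^2(\sigma_p+L)\big(m^{1/2}e^{-\lambda k/2}+m^{3/8}\big)\le Cp^2(\sigma_p+L)\,m^{1/2-\lambda/(4\log K)}.\tag{2.14}$$

The theorem follows because $\log K\le C\log\log R$. $\square$

#### 2.2.4 Improvement in the plane

The number $K$ grows with $R$ only because different blocks might need different values of $s$ in (2.12). In the plane we can exclude this, by comparing a trajectory with a time-reversed copy. Replace (H2) by:

**(H2′)** $d=2$, and either $q=(1,0)$ and $v=(0,1)$, or $q=(1,1)$ and $v=(1,-1)$.

The entries of a layer then form one of its two boundary lines, and the exits form the other. A *cut* is an interface between consecutive blocks. If a route jumps from $y$ to $z$ at a cut, its *position* there is $v\cdot(y+z)/2$.

*If the positions of two routes are in opposite weak orders at two cuts, then the routes touch at or between these cuts.* To see this, list the endpoints of the jumps of each route from the first cut to the second. Corresponding endpoints differ by multiples of $v$, and some two consecutive multiples have a non-positive product. If these belong to the two ends of a piece, the pieces share a vertex by planarity. If they belong to a jump, then $y'=y+kv$ and $z'=z-lv$ with $kl\ge0$. The function $\phi(t)=|z-y-tv|$ is convex, so $\phi(k)+\phi(l)\le\phi(0)+\phi(k+l)$, which is the touching condition.

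**Lemma 5.** *Assume* (H1) *and* (H2′). *There are absolute constants $\eta_2>0$ and $N_2$ with the following property. Let $L\le\eta_2$ and $j<j'$, and suppose that blocks $j-N_2,\dots,j'+N_2$ are $\eta_2$-additive for a boundary problem $G$. Then*

$$|\varphi_j(s)-\varphi_{j'}(s)|\le\kappa/2\qquad\text{for all }s.$$

**Proof.** By the Paley–Zygmund inequality, there is an absolute $p_0>0$ such that any symmetric $Z$ with $\mathbb EZ^2\ge\kappa^2/8$ and $\mathbb EZ^4\le4^5M$ satisfies $\mathbb P(Z\ge\kappa/4)\ge p_0$. Choose $\delta\in(0,1/10)$ so that

$$(1/2-5\delta)^4p_0-16\delta\ge p_0/20.\tag{2.15}$$

Put $N=N(\delta)$ and $N_2=4N$. Take $\eta_2\le\theta(\delta)$ with $512\,\eta_2/\kappa^2<p_0/20$.

**Step 1: positions are locally determined.** Let $W$ consist of $2N$ consecutive $\eta_2$-additive blocks, and let $t$ be its middle cut. Denote by $X_t(\omega)$ the position at $t$ of the optimal route for $G(\omega)$.

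Resample everything outside $W$, and apply lemma 2 with $G'=G$ to each half of $W$. With probability at least $1-2\delta$, the two optimal routes share an edge in each half. By uniqueness they then coincide in between, so they have the same position at $t$.

Given the noise in $W$, these two positions are independent and identically distributed. Their conditional mode $\widehat X_t$ is therefore a function of the noise in $W$ such that

$$\mathbb P(X_t\ne\widehat X_t)\le2\delta.\tag{2.16}$$

Since $L\le\theta(\delta)$, lemma 2 also applies with $G'=G^1$ and $\omega'=\omega$. In the same way, it shows that translating the boundary data by $v$ changes the position at $t$ with probability at most $2\delta$.

**Step 2: a reversed copy.** Choose $w\in\mathbb Z^2$ so that the point reflections

$$\iota_k(z)=w+kv-z,\qquad k\in\mathbb Z,$$

map each block $i$ onto block $j+j'-i$. They preserve the law of the noise, which we take to be defined on all layers. Write $t^*$ for the image of a cut $t$.

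The function $G_k(\omega)=G(\omega\circ\iota_k)$ is a boundary problem, and blocks $j-N_2,\dots,j'+N_2$ are $\eta_2$-additive for it. Step 1 therefore applies to its optimal route, whose positions are

$$X_t^k(\omega)=v\cdot(w+kv)-X_{t^*}(\omega\circ\iota_k).$$

Let $P_t(k)=\mathbb P(X_t^k>X_t)$. The last formula gives $(X_t^k-X_t)(\omega)=(X_{t^*}^k-X_{t^*})(\omega\circ\iota_k)$, and hence

$$P_t(k)=P_{t^*}(k).\tag{2.17}$$

Split blocks $j-4N,\dots,j-1$ into two windows of $2N$ blocks, with middle cuts $t_1$ and $t_2$. As $k$ runs from $-\infty$ to $+\infty$, each $P_{t_i}(k)$ goes from $0$ to $1$. The data of $G_k$ and $G_{k+1}$ differ by a translation by $v$, so by step 1 each increment is at most $2\delta$ in absolute value.

We can thus fix $k$ with $|P_{t_1}(k)+P_{t_2}(k)-1|\le2\delta$. After interchanging the names of the two cuts if necessary,

$$P_{t_1}(k)\ge1/2-\delta,\qquad1-P_{t_2}(k)\ge1/2-\delta.\tag{2.18}$$

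**Step 3: two crossings.** Take $G'=G_k$, and let $\omega'$ be $\omega$ with block $j$ resampled. Suppose that $\|f_j-f_j'\|\ge\kappa/4$. The variable $Z$ in (2.8) then satisfies $\mathbb P(Z\ge\kappa/4)\ge p_0$.

Consider the four events

$$\{\widehat X_t^k>\widehat X_t\}\ \text{ for }t=t_1,t_1^*,\qquad\{\widehat X_t^k\le\widehat X_t\}\ \text{ for }t=t_2,t_2^*.$$

By (2.16)–(2.18), each has probability at least $1/2-5\delta$. They depend on four disjoint windows, none of which contains block $j$. So these events and $Z$ are mutually independent.

The noises $\omega$ and $\omega'$ agree on the four windows. By (2.16), outside an event of probability at most $16\delta$, the routes for $G(\omega)$ and $G'(\omega')$ have positions $\widehat X_t$ and $\widehat X_t^k$ at all four cuts.

By (2.15), with probability at least $p_0/20$, we therefore have $Z\ge\kappa/4$ while the routes touch on both sides of block $j$. On this event $D\le0$, by lemma 1. But (2.8) gives

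$$\mathbb P(|D-Z|\ge\kappa/4)\le512\,\eta_2/\kappa^2<p_0/20,$$

a contradiction.

Hence $\|f_j-f_j'\|<\kappa/4$. Since $f_j'(\omega)=f_{j'}(\omega\circ\iota_k)$, we have $\|f_j'-(f_j')^s\|=\varphi_{j'}(-s)=\varphi_{j'}(s)$. The triangle inequality completes the proof. $\square$

**Theorem 2 (Planar variance contraction).** *Assume* (H1) *and* (H2′). *There is an absolute $\varepsilon_0>0$ such that, for all $p\ge4$,*

$$\|F-\mathbb EF\|_p\le Cp^2(\sigma_p+L)\,m^{1/2-\varepsilon_0}.$$

**Proof.** Take $K=M+N_1+2N_2$ and $\eta=\min(\eta_1,\eta_2)$. The proof of lemma 4 is unchanged up to (2.11).

Suppose that all $K$ blocks are $\eta$-additive, and let $j=N_2+1$. Since $f_j$ depends on finitely many weights, some $s$ satisfies (2.12) for block $j$. By lemma 5,

$$\kappa/2\le\varphi_i(s)\le3\kappa\qquad\text{for }j\le i<j+N_1.$$

This contradicts lemma 3.

So at least one block is not $\eta$-additive, and (2.9) holds with $\lambda=\eta^2/(8K)$. Inequality (2.14) follows as before, and now $K$ is an absolute constant. $\square$

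### 2.3 Strength of the theorems

The exponent $\varepsilon_0$ does not depend on the law of the weights. It is very small, and the method does not approach the conjectured planar value $\chi=1/3$.

For $d\ge3$, theorem 1 saves more than any power of $\log m$ when $R$ is polynomial in $m$, but it does not save a power of $m$. The missing step is lemma 5, whose proof uses planarity. We do not prove $\chi<1/2$ in these dimensions.

## 3 Application to the lattice

### 3.1 Fluctuations of the passage time

Let $\varepsilon_0\le1/8$ be valid in both theorems, and put $\varepsilon=\varepsilon_0/30$. Define

$$\psi(n)=n^{1/2-\varepsilon_n},\qquad\varepsilon_n=\begin{cases}\varepsilon&\text{if }d=2,\\ \varepsilon/\log\log n&\text{if }d\ge3.\end{cases}$$

From now on, $c$, $C$ and the meaning of "large" may depend on $d$ and on the law of $\tau_e$, but not on the direction of $x$.

**Theorem 3.** *Assume* (2.1). *For every $x\in\mathbb Z^d$ with $n=|x|$ large,*

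$$\operatorname{Var}T(0,x)\le\psi(n)^2,\qquad\mathbb P\big(|T(0,x)-\mathbb ET(0,x)|>\psi(n)\big)\le\exp(-\log^{4/3}n).$$

**Proof.** We approximate $T=T(0,x)$ by an average of boundary problems.

**Step 1: the direction of the layers.** Take a linear form $\rho\le\mu$ with $\rho(x)=\mu(x)$. We claim that there are $\nu\in[c,C]$ and $q\in\mathbb Z^d$, with $|q|\le C$, such that

$$|\rho(z)-\nu\,q\cdot z|\le\mu(z)/2\qquad\text{for all }z.\tag{3.1}$$

If $d\ge3$, take $\nu=\min_{|z|=1}\mu(z)$, the minimum being over real vectors, and round the coefficients of $\rho/\nu$ to the nearest integers.

If $d=2$, we may assume by symmetry that the coefficients of $\rho$ satisfy $\rho_1\ge\rho_2\ge0$. Take $\nu=\rho_1$. Take $q=(1,0)$ if $\rho_2\le\rho_1/2$, and $q=(1,1)$ otherwise. The left side of (3.1) is at most $\rho_1|z_2|/2$. By symmetry and convexity, $\rho_1|z_2|\le\mu((0,z_2))\le\mu(z)$, which proves the claim.

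By (3.1), $H:=q\cdot x$ lies in $[cn,Cn]$. Fix a non-zero integer vector $v\perp q$ with $|v|\le C$, chosen as in (H2′) if $d=2$.

**Step 2: the boundary problems.** Put

$$r=\lceil n^{4/5}\rceil,\qquad m=\lfloor H/r\rfloor-1,\qquad b=1+\log^2n,\qquad\omega_e=\min(\tau_e,\log^2n)+U_e/n,$$

where the $U_e$ are additional independent variables, uniform on $[1,2]$. Then (H1) holds with $b_0=1/n$.

For each $h\in\{0,\dots,r-1\}$, form the layers of section 2.2.1. Let $\alpha(z)$ be the least cost of a walk from $0$ within the levels $(-r,h]$, followed by a jump to $z$. Let $\beta(z)$ be the least cost of a jump from $z$, followed by a walk to $x$ within the levels $(h+mr,H+r]$. The weights in these two regions form the noise of index $0$, and we count the two walks as pieces.

Let $F_h$ be the resulting boundary problem on layers $1,\dots,m$. Following a coordinate axis and then jumping to $x$ shows that $F_h\le Cbn$. Each edge and each unit of jump costs at least $1/n$. Hence (H2) holds with $R=n^3$.

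**Step 3: a likely event.** Let $\Lambda$ be the ball of radius $n^3$. Let $\mathcal G$ be the event that:

- (a) $\tau_e\le\log^2n$ for all edges in $\Lambda$;
- (b) every self-avoiding path that starts in $\Lambda$ and has $k\ge\log^2n$ edges has time at least $c_1k$;
- (c) $|T(y,z)-\mu(z-y)|\le|z-y|^{1/2}\log^2n$ for all $y,z\in\Lambda$.

By (2.1), (F1)–(F3) and a union bound,

$$\mathbb P(\mathcal G^c)\le e^{-c\log^2n}.\tag{3.2}$$

On $\mathcal G$, fix a self-avoiding path $\Gamma$ attaining $T$. By (b) and (c), it exists and has at most $Cn$ edges.

**Step 4: backtracking is limited.** We work on $\mathcal G$. Call a subpath of $\Gamma$ from $y$ to $z$ *idle* if it has $\ell\ge\log^5n$ edges and $q\cdot(z-y)\le2|q|$. For such a subpath, (b) and (c) give $\mu(z-y)\ge c_1\ell/2$. Then (3.1) gives

$$(\mu-\rho)(z-y)\ge c_1\ell/5.$$

Suppose that $k$ edge-disjoint idle subpaths have $S$ edges in total. Their endpoints divide $\Gamma$ into at most $2k+1$ parts. Applying (c) to each part, and using $\mu\ge\rho$ and Cauchy–Schwarz, we get

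$$\mu(x)+\sqrt n\log^2n\ \ge\ T\ \ge\ \rho(x)+c_1S/5-C\sqrt{kn}\log^2n.$$

Therefore

$$S\le C\sqrt{kn}\log^2n.\tag{3.3}$$

The case $k=1$ shows that the level along $\Gamma$ never drops by $r/2$ or more.

For $0\le j<H$, let $\Gamma_j$ be the shortest subpath of $\Gamma$ containing all its edges between levels $\le j$ and levels $>j$. Let $\ell_j$ be its number of edges. It is idle if $\ell_j\ge\log^5n$, so $\ell_j\le C\sqrt n\log^2n$.

Fix $t\ge\log^5n$. The $\Gamma_j$ with $\ell_j\ge t$ are intervals of $\Gamma$, so some edge-disjoint subfamily covers at least half of their union. For this subfamily $k\le S/t$, and (3.3) gives $S\le Cn\log^4n/t$. Each edge crosses at most $|q|$ levels, so

$$\#\{j:\ell_j\ge t\}\le Cn\log^4n/t.$$

Summing over $t$, we obtain

$$\sum_j\ell_j\le Cn\log^5n.\tag{3.4}$$

**Step 5: approximation.** Still on $\mathcal G$, replace each $\Gamma_{h+ir}$, $0\le i\le m$, by a jump. Since the level never drops by $r/2$, these subpaths are disjoint and in order, and the result is admissible for $F_h$.

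Conversely, filling the jumps of an optimal route with shortest lattice paths gives a walk from $0$ to $x$ in $\Lambda$. By (a), its time is at most $F_h$. Thus

$$T\le F_h\le T+C+b\sum_{i=0}^m\ell_{h+ir}.$$

Put $\overline F=r^{-1}\sum_hF_h$. The bound on each $\ell_j$ and (3.4) give, on $\mathcal G$,

$$F_h\le\mu(x)+r,\qquad0\le\overline F-T\le n^{1/4}.\tag{3.5}$$

**Step 6: the noise intensity.** On $\mathcal G$, let $\pi$ be a piece of an optimal route for $F_h$, running from $y$ to $z$, with total time $\tau(\pi)$. Filling the jumps as above gives

$$T(0,y)+\tau(\pi)+T(z,x)\le\mu(x)+r.$$

By (b), $|y|,|z|\le Cn$. The piece spans at most $3r$ levels, so (c) and (3.1) imply

$$\tau(\pi)\le\rho(z-y)+2r\le\tfrac12\mu(z-y)+Cr\le\tfrac12\tau(\pi)+Cr.$$

Since $\pi$ is self-avoiding, (b) shows that it has at most $C_1r$ edges, for a constant $C_1$.

Define $F_h^*$ by restricting the minimum to routes in $\Lambda$ whose pieces are self-avoiding and have at most $C_1r$ edges. For $C_1$ large, $F_h^*\le Cbn$ always, and $F_h^*=F_h$ on $\mathcal G$.

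As a function of the noise of any one index $i$, $F_h^*$ is concave and $\sqrt{2C_1r}$-Lipschitz in the Euclidean norm. Talagrand's inequality [18] says that a convex $1$-Lipschitz function of independent variables in $[0,1]$ is sub-Gaussian with an absolute constant. It gives

$$\|F_h^*-\mathbb E_iF_h^*\|_p\le Cb\sqrt{pr}.$$

Take $p=\sqrt{\log n}$. By (3.2), $\|F_h-F_h^*\|_p\le1$. Hence $\sigma_p+L\le Cb\sqrt{pr}$.

**Step 7: conclusion.** Apply theorem 2 if $d=2$, and theorem 1 if $d\ge3$. Since $mr\le Cn$ and $m\ge cn^{1/5}$,

$$\|F_h-\mathbb EF_h\|_p\le n^{1/2-3\varepsilon_n}\log^4n.$$

The same bound holds for the average $\overline F$. Comparison with a fixed path gives $\|T\|_{2p}\le Cpn$, so (3.2) and (3.5) give $\|T-\overline F\|_p\le2n^{1/4}$. Therefore, for large $n$,

$$\|T-\mathbb ET\|_p\le n^{1/2-2\varepsilon_n}.$$

This implies the variance bound. By Markov's inequality, the probability in the statement is at most $n^{-p\varepsilon_n}\le\exp(-\log^{4/3}n)$. $\square$

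### 3.2 Passage times and their deterministic limit

Theorem 3 also controls the distance to the time constant. The deduction uses a path-halving argument due to Burago [8].

**Corollary 1.** *Assume* (2.1). *For $n=|x|$ large,*

$$0\le\mathbb ET(0,x)-\mu(x)\le C\psi(n).$$

*In particular, on $\mathbb Z^2$,*

$$\mathbb E\big(T(0,x)-\mu(x)\big)^2\le C|x|^{1-2\varepsilon}.$$

**Proof.** The function $t(z)=\mathbb ET(0,z)$ is subadditive and satisfies $\mu(z)\le t(z)\le C|z|$. For large arguments, $\psi$ is increasing and $\psi(sn)\le\sqrt s\,\psi(n)$ for $s\ge1$.

By (F1), theorem 3 and a union bound, the following hold together with positive probability:

- $T(0,2x)\le t(2x)+C\psi(n)$;
- $T(0,2x)$ is attained by a path with at most $Cn$ edges;
- $T(y,z)\ge t(z-y)-C\psi(n)$ for all $y,z$ in the ball of radius $Cn$.

The last inequality is trivial when $|z-y|\le n^{1/3}$, so theorem 3 is needed only for the other pairs.

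The Hobby–Rice theorem [14] states that, given $d$ integrable functions on an interval, one can cut the interval into at most $d+1$ subintervals so that each function has the same integral over the odd ones as over the even ones. Apply it to the coordinates of the velocity of the optimal path, and round the cut points to vertices. The displacements of the odd arcs then sum to $x+O(1)$, and so do those of the even arcs.

Adding the passage times of the arcs and using subadditivity gives

$$2t(x)\le t(2x)+C\psi(n).$$

Applying this inequality to each $2^kx$, we conclude that

$$t(x)-\mu(x)=\sum_{k\ge0}\frac{2t(2^kx)-t(2^{k+1}x)}{2^{k+1}}\le C\psi(n)\sum_{k\ge0}2^{-k/2}.\qquad\square$$

## A Appendix

### A.1 Disjoint occurrence for real-valued noises

We use the van den Berg–Kesten inequality [7] in the following form, and include its standard proof.

**Lemma 6.** *Let $\xi=(\xi_1,\dots,\xi_n)$ have independent real coordinates. Let $\mathscr A$ and $\mathscr A'$ be finite families of decreasing Borel events, each given with a set of coordinates that determines it, called its support. The probability that a member of $\mathscr A$ and a member of $\mathscr A'$ with disjoint supports both occur is at most $\mathbb P(\bigcup\mathscr A)\,\mathbb P(\bigcup\mathscr A')$.*

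**Proof.** Let $\xi'$ be an independent copy of $\xi$. Let $\mathcal H_k$ be the event that there are $A\in\mathscr A$ and $A'\in\mathscr A'$, with supports meeting only within $\{1,\dots,k\}$, such that

$$\xi\in A,\qquad(\xi_1',\dots,\xi_k',\xi_{k+1},\dots,\xi_n)\in A'.$$

The claim is that $\mathbb P(\mathcal H_0)\le\mathbb P(\mathcal H_n)$.

Freeze all variables except $\xi_k$ and $\xi_k'$. Let $S$ be the set of values of $\xi_k$ for which $\mathcal H_{k-1}$ is realized by a pair with $k$ outside the support of $A'$. Define $S'$ likewise, with $k$ outside the support of $A$. Then $\mathcal H_{k-1}=\{\xi_k\in S\cup S'\}$.

Both sets are decreasing subsets of $\mathbb R$, so one contains the other. Each of the events $\{\xi_k\in S\}$ and $\{\xi_k'\in S'\}$ implies $\mathcal H_k$. Hence $\mathbb P(\mathcal H_{k-1})\le\mathbb P(\mathcal H_k)$ for every $k$. $\square$
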